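\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[Noncollapsed almost Ricci-flat manifolds]{Noncollapsed almost Ricci-flat manifolds without Ricci-flat metrics}
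\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We glue arbitrarily varying families of Eguchi-Hanson spaces into Ricci-flat orbifolds so that the Ricci curvature tends to zero uniformly. In every dimension $n\ge5$ this gives a closed, noncollapsed, almost Ricci-flat manifold with no Ricci-flat metric, which answers a question of Kapovitch and Lott in the negative. The examples include simply connected spin manifolds with nonzero $\hat A$-genus, and $6$-manifolds with $b_1=2$ that do not fibre over the circle.
\end{abstract}

\maketitle

\section{Introduction}

In 1978, Gromov~\cite{Gromov} observed that Cheeger's finiteness arguments yield a pinching theorem for flat metrics: a closed $n$-manifold with diameter at most $1$, volume at least $v$ and curvature smaller than some $\varepsilon(n,v)$ carries a flat metric. Kapovitch and Lott~\cite{KL} asked whether the same is true for the Ricci tensor. Call a closed connected manifold $M$ \emph{noncollapsed almost Ricci-flat} if there are $v>0$ and metrics $g_i$ with
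\begin{equation}\label{eq:def}
\diam(M,g_i)\le1,\qquad \vol(M,g_i)\ge v,\qquad \sup_M|\Ric(g_i)|\to0 .
\end{equation}
Must such a manifold admit a Ricci-flat metric?

The answer is yes in dimension at most $3$, where the Ricci tensor determines the curvature. By Anderson's compactness theorem~\cite{Anderson90}, it is yes in all dimensions if the injectivity radius is bounded below. In dimension $4$, Kapovitch and Lott proved that it is yes if $M$ has infinite fundamental group, and also if $M$ is spin with $\hat A(M)\ne0$. Without the volume bound there are counterexamples, such as nilmanifolds and the manifolds of~\cite{Anderson92}; see \cite{Lott,Sung} for more on the collapsing case. In the noncollapsed case, Biquard~\cite{Biquard}, Brendle-Kapouleas~\cite{BK} and Ozuch~\cite{Ozuch} found obstructions to perturbing certain glued metrics to Einstein metrics. These obstructions do not exclude other Ricci-flat metrics on the same manifold, and to our knowledge no counterexample was known in any dimension.

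We show that the answer is no in every dimension above four, and that neither condition of Kapovitch and Lott remains sufficient there.

\begin{thm}\label{thm:main1}
\begin{enumerate}
\item For every $n\ge5$ there is a noncollapsed almost Ricci-flat $n$-manifold with fundamental group $\Z^{n-4}$ which admits no metric of nonnegative Ricci curvature.
\item For every $m\ge2$ there is a simply connected, spin, noncollapsed almost Ricci-flat $4m$-manifold with $\hat A$-genus $2^m$ which admits no metric of nonnegative scalar curvature.
\end{enumerate}
\end{thm}

\begin{remark}
The question in dimension $4$ is not decided here.
\end{remark}

Here is an outline of the argument. Joyce and Karigiannis~\cite{JK} resolve a codimension four orbifold locus by a family of Eguchi-Hanson spaces of size $t$, whose parameter has to be nowhere vanishing and harmonic. Chiu, Platt and Spicer~\cite{CPS} recently produced such parameters by an adiabatic argument on K3 fibrations. They choose their ansatz so that the component of the error along the kernel of the fibre Laplacian cancels, and they remove the rest by inverting the operator on a product model.

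Our argument has a similar shape, but concerns the Ricci tensor of the Eguchi-Hanson family itself. With a suitable connection, the Ricci tensor is bounded as $t\to0$ and concentrates on the bubbles. The kernel of the fibre operator is $3$-dimensional. We cancel the component of the error along it by adding to the ansatz a term of quadratic growth, which amounts to giving the orbifold some Weyl curvature along its singular locus. This is Biquard's obstruction~\cite{Biquard}, used to balance another error. The added term solves the linearised Ricci-flat equation on $\R^4$, so a logarithmic cutoff removes it at a cost of $O(1/|\log t|)$ in the Ricci tensor. (Logarithmic cutoffs appear in \cite[Section~7.3]{Ozuch} in connection with one-sided Ricci bounds.) As a result the parameter need not be harmonic, and we may take it in homotopy classes that are incompatible with Ricci-flat metrics.

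We can also let the parameter vanish, using Li's Calabi-Yau metric on $\C^3$~\cite{Li1,Li2} as a local model. This produces K3 fibrations with Lefschetz singularities, and bears on a second problem. Yamaguchi~\cite{Yamaguchi} proved that a manifold with almost nonnegative Ricci curvature and bounded sectional curvature fibres over a torus of dimension $b_1$. Recent fibration theorems under other regularity assumptions can be found in \cite{HHWZ,JWang}. The collapsing examples of~\cite{Anderson92} show that some assumption is needed. We find that a lower volume bound is not enough, even together with two-sided Ricci pinching.

\begin{thm}\label{thm:main2}
There is $v>0$ such that for every $k\ge1$ there is a closed $6$-manifold $M_k$, with metrics satisfying \eqref{eq:def}, which has fundamental group $\Z^2$ and Euler characteristic $-2k$. In particular, no finite cover of $M_k$ has a nowhere-vanishing $1$-form, fibres over the circle, or admits a metric of nonnegative Ricci curvature.
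\end{thm}

When the base of the family is a point, the method answers a question of Ozuch \cite[Section~7.3]{Ozuch}. He asked whether $S^4/\Z_2$ can be desingularised by Eguchi-Hanson spaces with $\Ric-3g\to0$ in $L^\infty$, having obtained this in $L^p$ for all $p<\infty$.

\begin{thm}\label{thm:main3}
Let $(M_o,g_o)$ be a compact $4$-orbifold with $\Ric(g_o)=\lambda g_o$, all of whose singularities are modelled on $\R^4/\{\pm1\}$. Let $M$ be obtained by gluing in an Eguchi-Hanson space at each singular point. Then $M$ has metrics $g_t$ which converge to $(M_o,g_o)$ in the Gromov-Hausdorff sense as $t\to0$ and satisfy $|\Ric(g_t)-\lambda g_t|\le C/|\log t|$.
\end{thm}

Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:analysis} contains the gluing construction, and Section~\ref{sec:lefschetz} extends it to singular fibres. The three theorems are deduced in Section~\ref{sec:examples}.

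\section{Preliminaries}\label{sec:prelim}

\subsection{The linearised Ricci tensor}

Let $g$ be a metric and $u$ a symmetric $2$-tensor with $|u|\le\frac12$. The Levi-Civita connections of $g+u$ and $g$ differ by a tensor of the form $(g+u)^{-1}*\nabla u$. Hence
\begin{equation}\label{eq:taylor}
\Ric(g+u)=\Ric(g)+L_gu+O\big(|u||\nabla^2u|+|\nabla u|^2\big),
\end{equation}
with a constant depending only on the dimension, where
\[
2(L_gu)_{ij}=\nabla^k\nabla_iu_{jk}+\nabla^k\nabla_ju_{ik}-\nabla^k\nabla_ku_{ij}-\nabla_i\nabla_j\tr u .
\]
Write $\cB u=\dv u-\frac12d\tr u$ for the Bianchi operator, $\Delta_L$ for the Lichnerowicz Laplacian, and $\nabla^{\rm sym}\xi$ for the symmetrised derivative of a $1$-form. If $g$ is Ricci-flat, then (see \cite[Chapter~1]{Besse})
\begin{equation}\label{eq:identities}
L_g=\tfrac12\Delta_L+\nabla^{\rm sym}\cB,\qquad \cB L_g=0,\qquad \cB\nabla^{\rm sym}=-\tfrac12\nabla^*\nabla,\qquad \cB\Delta_L=\nabla^*\nabla\cB .
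\end{equation}

\subsection{Eguchi-Hanson spaces and their families}

An Eguchi-Hanson space $(Z,g_Z)$ is the blow-up of $\C^2/\{\pm1\}$ with the Eguchi-Hanson metric of some size. It is hyperk\"ahler, with complex structures $I_1,I_2,I_3=I_1I_2$, where $I_1$ is that of the blow-up. The blow-down map gives the \emph{standard chart} $y$ at infinity, and we put $r=|y|$. In this chart $g_Z$ and the $I_a$ differ by $O(r^{-4})$ from the Euclidean metric $g_e$ and from constant complex structures, which we also call $I_a$. Let $C^{m,\alpha}_\delta$ be the usual weighted H\"older space of tensors of size $O(r^\delta)$.

\begin{prop}[\cite{Bartnik,Biquard}]\label{prop:EH}
Let $-2<\delta<0$. On any tensor bundle over $Z$, the operator $\nabla^*\nabla\colon C^{m+2,\alpha}_\delta\to C^{m,\alpha}_{\delta-2}$ is an isomorphism. On symmetric $2$-tensors, $\Delta_L$ is Fredholm between the same spaces, and its image is the annihilator of its kernel $\cK$ under the $L^2$ pairing. Viewed as endomorphisms, the tensors $o_a=I_a\eta$, $a=1,2,3$, form a basis of $\cK$. Here $\eta$ is the $L^2$ harmonic anti-self-dual form. It can be normalised so that $\eta=r^{-4}\eta_0+O(r^{-8})$, with corresponding bounds on derivatives, where $\eta_0$ equals $I_1$ on the span of $y$ and $I_1y$, and $-I_1$ on its orthogonal complement.
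\end{prop}

\begin{definition}
An \emph{Eguchi-Hanson family} over a manifold $B$ is a fibre bundle $\pi\colon P\to B$ with smoothly varying metrics $g_b$ on the fibres $P_b$, each isometric to an Eguchi-Hanson space, together with a \emph{chart at infinity}. This is a fibre-preserving diffeomorphism from the complement of a subset proper over $B$ onto a set
\[
\{(b,y)\in B\times\R^4/\{\pm1\}:|y|>r_0(b)\},\qquad r_0>0\text{ continuous},
\]
in which $g_b-g_e=O_\infty(r^{-4})$.
\end{definition}

Here and below, $u=O_\infty(r^\delta)$ means that $u$ is smooth and that its components satisfy $|\partial_b^i\partial_y^ju|\le C_{ij}r^{\delta-j}$ for all $i,j$ and large $r$, locally uniformly in $b$. We extend $r$ from the region where $|y|$ is large to a smooth function $r\ge1$ on $P$. We also fix a cutoff function $\chi$ which is supported in the chart and equals $1$ for large $r$.

\begin{remark}\label{rem:charts}
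On each fibre, the given chart and the standard one differ by a map $F(y)=Uy+O(r^{-3})$ with $U\in O(4)$, with corresponding bounds on derivatives. Indeed, lift $F$ to an odd map on the double cover. Then $\partial F$ is bounded, and the transformation law for Christoffel symbols gives $\partial^2F=O(r^{-5})$. Now integrate twice.
\end{remark}

\begin{ex}[Twistor families]\label{ex:twistor}
Let $S^2$ be the sphere of complex structures $\sum_a c_aI_a$ on $\R^4$, and let $\zeta\colon B\to S^2$ be smooth. The blow-ups of $(\R^4,\zeta(b))/\{\pm1\}$, with Eguchi-Hanson metrics of a fixed size, form an Eguchi-Hanson family $P^\zeta$. Its chart is the blow-down map.
\end{ex}

\begin{ex}[Families of quadrics]\label{ex:quadric}
Let $q(z)=z_1^2+z_2^2+z_3^2$ and $Q_w=\{q=w\}\subset\C^3$. For $w\ne0$, the function $\psi=\sqrt{|z|^2+|w|}$ is a K\"ahler potential for an Eguchi-Hanson metric on $Q_w$~\cite{Stenzel}. The map
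\[
z_0(y)=\tfrac1{2\sqrt2}\big(y_1^2-y_2^2,\ \sqrt{-1}(y_1^2+y_2^2),\ 2y_1y_2\big)
\]
identifies $\C^2/\{\pm1\}$ with $Q_0$, and $|z_0|=r^2/2$. The formula
\begin{equation}\label{eq:chart}
z=z_0(y)+\frac{w}{2|z_0(y)|^2}\,\overline{z_0(y)},\qquad r^4>2|w|,
\end{equation}
parametrises the complement of the vanishing sphere $\{|z|^2=|w|\}$ in $Q_w$. In this chart, the complex structure $J_w$ of $Q_w$ is smooth in $(w,y)$, including at $w=0$, and is invariant under $(w,y)\mapsto(c^4w,cy)$ for $c>0$. This and a direct computation give
\begin{equation}\label{eq:psi}
J_w-J_0=O_\infty(r^{-4}),\qquad \psi=\tfrac12r^2+|w|r^{-2}.
\end{equation}
So for any smooth $f\colon B\to\C\setminus\{0\}$, the space
\[
P_f=\{(b,z)\in B\times\C^3:q(z)=f(b)\}
\]
is an Eguchi-Hanson family.

Suppose instead that $B$ is a flat $2$-torus, and that $f\colon B\to\C$ is smooth and is a local isometry near each of its zeros. Then $P_f$ is still a smooth manifold with the chart \eqref{eq:chart}. We call it a \emph{Lefschetz family}.
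\end{ex}

\subsection{A Calabi-Yau metric on $\C^3$}

The following metric was constructed by Li~\cite{Li1}; see also \cite{CR,Sz}. For $z\in\C^3$ put
\[
R=|z|^{1/2},\qquad \rho=\Big(|q(z)|^2+\sqrt{|z|^2+1}\Big)^{1/2},\qquad \phi_\infty=\tfrac12|q(z)|^2+\sqrt{|z|^2+\rho}.
\]

\begin{thm}[{\cite{Li1}, \cite[Section~2]{Li2}}]\label{thm:Li}
There is a smooth function $\phi'$ such that $\ddb(\phi_\infty+\phi')$ is a complete Ricci-flat K\"ahler metric on $\C^3$. Outside a compact set, $\rho$ is uniformly equivalent to the distance from the origin, and
\begin{equation}\label{eq:Li}
|\nabla^j\phi'|\le C(j,\delta)\,\rho^\delta R^{-j}\qquad\text{for all }j\ge0\text{ and }\delta>-1 .
\end{equation}
\end{thm}

In the doubly weighted spaces of \cite{Li2,Sz}, estimate \eqref{eq:Li} reads $\phi'\in C^{k,\alpha}_{\delta,0}$, since the product of the two weights is comparable to $R$. We only use $\delta=-5/8$. As $\rho^\delta R^{-2}\to0$, it makes no difference whether \eqref{eq:Li} is measured with the Ricci-flat metric or with $\ddb\phi_\infty$.

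\section{Almost Ricci-flat metrics}\label{sec:analysis}

\subsection{Setup}

Let $X_0=(\R^4/20\Z^4)/\{\pm1\}$. The balls of radius $4$ about its sixteen singular points are disjoint, and each has a coordinate $x\in\R^4/\{\pm1\}$. Let $X_1$ be the complement of the sixteen balls $\{|x|<1\}$.

Let $(B,g_B)$ be a closed connected Ricci-flat manifold, and let each of $P_1,\dots,P_{16}$ be an Eguchi-Hanson family or a Lefschetz family over $B$. For such a family $P$ and small $t>0$, put $x=ty$ and let $P(t)$ be the complement of $\{|x|>3\}$ in $P$. Gluing the $P_j(t)$ to $B\times X_1$ along $\{1\le|x|\le3\}$ gives a closed manifold $M$ with a map $M\to B$. Its diffeomorphism type does not depend on $t$.

\begin{thm}\label{thm:gluing}
There are $D,v>0$, depending only on $(B,g_B)$, such that for all sufficiently small $t$ the manifold $M$ has a metric $g_t$ with
\[
\diam(M,g_t)\le D,\qquad\vol(M,g_t)\ge v,\qquad|\Ric(g_t)|\le C/|\log t| .
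\]
\end{thm}

Constants $C$ may depend on the families, but never on $t$. The theorem reduces to a statement about a single family.

\begin{prop}\label{prop:local}
Let $P$ be an Eguchi-Hanson family or a Lefschetz family over $B$. For small $t$ there are metrics $g^P_t$ on $P(t)$ such that
\begin{enumerate}
\item $|\Ric(g_t^P)|\le C/|\log t|$;
\item on $\{1\le|x|\le3\}$, $g^P_t$ converges smoothly to $g_B+|dx|^2$;
\item every point is joined to $\{|x|\ge1\}$ by a path whose length is bounded by an absolute constant.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
Interpolate between each $g_t^{P_j}$ and the product metric by a fixed cutoff on $\{1\le|x|\le2\}$. The interpolation error is controlled by the rate of convergence in (2), which the proofs below show to be $O(t)$ in $C^2$. Together with (1), this gives the Ricci bound. The metrics converge smoothly to the product on $B\times X_1$. This gives the volume bound and, with (3), the diameter bound.
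\end{proof}

We prove Proposition~\ref{prop:local} for Eguchi-Hanson families in this section, and for Lefschetz families in the next. For the sake of the second case, we now allow the Ricci-flat base to be noncompact. All estimates are then uniform over compact subsets of $B$.

\subsection{The ansatz}

Let $V\subset TP$ be the vertical bundle. A connection assigns to each $X\in T_bB$, linearly, a lift $\tilde X$ along $P_b$. In the chart, $\tilde X=X+A_X$ with $A_X$ vertical. Let $\dot g_X$ be the Lie derivative of the fibre metric along $\tilde X$. We call the connection \emph{decaying} if $A=O_\infty(r^{-3/2})$, and \emph{balanced} if in addition
\[
\dv\dot g_X=d\tr\dot g_X\qquad\text{on every fibre, for all }X .
\]
These conditions are preserved when connections are combined by a partition of unity on $B$.

Locally over $B$, we can trivialise $P$ by a map which is the identity in $y$ for large $r$. A section of class $O_\infty(r^\delta)$ is then the same as a smooth map from the base to $C^{m,\alpha}_\delta$ for every $m$, and the operators of Proposition~\ref{prop:EH} depend smoothly on $b$.

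\begin{lemma}\label{lem:connection}
Every Eguchi-Hanson family has a balanced connection.
\end{lemma}

\begin{proof}
Start with a connection for which $A=0$ for large $r$, so that $\dot g_X=O_\infty(r^{-4})$. By Proposition~\ref{prop:EH} there is a unique vertical field $\xi_X=O_\infty(r^{-3/2})$ with $\nabla^*\nabla\xi_X=\cB\dot g_X$ on each fibre. Adding $\xi_X$ to $\tilde X$ adds $2\nabla^{\rm sym}\xi_X$ to $\dot g_X$. By \eqref{eq:identities}, the new connection has $\cB\dot g_X=0$. All fibres are Ricci-flat, so $L_{g_b}\dot g_X=0$ and hence $\Delta_L\dot g_X=0$. Thus $\tr\dot g_X$ is a decaying harmonic function. It therefore vanishes, and so does $\dv\dot g_X$.
\end{proof}

Given a decaying connection, let $G_t$ be the metric which equals $g_B$ on horizontal vectors and $t^2g_b$ on vertical vectors, and makes the two orthogonal. Equip $W=\pi^*TB\oplus V$ with the metric $g_B\oplus g_b$. \emph{We regard tensors on $P$ as tensors on $W$ by means of the isometry}
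\[
W\to(TP,G_t),\qquad (X,U)\mapsto\tilde X+t^{-1}U .
\]
Over $b\in B$, a tensor on $W$ is also a translation-invariant tensor on the Ricci-flat product $T_bB\times P_b$. From now on $\nabla^{(0)}$, $L$, $\cB$ and $\Delta_L$ denote the operators of this product. They do not depend on $t$, and they commute with multiplication by functions on $B$. We put $s=tr$, so that $s\ge t$.

\begin{lemma}\label{lem:expansion}
For a decaying connection, the following hold.
\begin{enumerate}
\item The Levi-Civita connection of $G_t$ is $\nabla=t^{-1}\nabla^{(0)}+\nabla^{(1)}+t\nabla^{(2)}$. The operators $\nabla^{(1)}$ and $\nabla^{(2)}$ are independent of $t$ and preserve $O_\infty(r^\delta)$, while $\nabla^{(0)}$ maps it to $O_\infty(r^{\delta-1})$.
\item $\Ric(G_t)=t^{-1}E_{-1}+E_0+tE_1+t^2E_2$, where the $E_i$ are independent of $t$, $E_0=O_\infty(r^{-5/2})$, and $E_1,E_2$ are bounded.
\item $E_{-1}=0$ if and only if the connection is balanced. In that case $\cB E_0=0$.
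\end{enumerate}
\end{lemma}

\begin{proof}
Let $e_i$ be the lifts of a local orthonormal frame of $B$. Let $e_a$ be a local $g_b$-orthonormal frame of $V$, with $e_a=\partial_{y_a}+O_\infty(r^{-4})$ in the chart. The structure functions of $(e_i,e_a)$ that can be nonzero are
\[
c_{ab}^c=O_\infty(r^{-5}),\qquad c_{ia}^b=O_\infty(r^{-5/2}),\qquad c_{ij}^a=O_\infty(r^{-3/2}),\qquad c_{ij}^k,
\]
the last being pulled back from $B$. For the $G_t$-orthonormal frame $(e_i,t^{-1}e_a)$ they become $t^{-1}c_{ab}^c$, $c_{ia}^b$, $tc_{ij}^a$ and $c_{ij}^k$. The Koszul formula now gives (1).

The Ricci tensor is a linear combination of frame derivatives of structure functions and of products of two structure functions. It is therefore a Laurent polynomial in $t$, with degrees between $-2$ and $2$ and bounded coefficients. The coefficient of $t^{-2}$ is $\Ric(g_b)=0$. In the coefficient of $t^0$, the terms involving only the $c_{ij}^k$ add up to $\Ric(g_B)=0$. The others have the form
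\[
e_j(c_{ia}^b),\qquad e_b(c_{ij}^a),\qquad c_{ia}^bc_{jc}^d,\qquad c_{ia}^bc_{jk}^l,\qquad c_{ab}^cc_{ij}^d,
\]
and each is $O_\infty(r^{-5/2})$. This proves (2).

In O'Neill's formulas \cite[9.36]{Besse}, the only terms of order $t^{-1}$ are the Codazzi terms in the mixed components. The second fundamental form of a fibre in the direction $\tilde X$ is $\frac12\dot g_X$, so
\[
E_{-1}(X,U)=\tfrac12(\dv\dot g_X-d\tr\dot g_X)(U).
\]
If this vanishes, then the coefficient of $t^{-1}$ in the contracted Bianchi identity of $G_t$ is $\cB E_0$. This proves (3).
\end{proof}

One consequence of (1) is that
\begin{equation}\label{eq:scale}
u=O_\infty(r^\delta)\quad\Longrightarrow\quad|\nabla^ju|\le C_jr^\delta s^{-j}\ \text{ on }\{s\le3\}.
\end{equation}
This also holds when $u$ depends on $t$, provided its $O_\infty$ bounds on $\{s\le3\}$ are uniform.

\subsection{Cancelling the obstruction}

For a balanced connection, the Ricci tensor of $G_t$ is $E_0+O(t)$. We cannot expect to remove $E_0$ by a decaying correction, because it need not be orthogonal to $\cK$. Let $\cH$ be the space of symmetric $2$-tensors on $\R^4$ with homogeneous quadratic coefficients which are harmonic, trace-free and divergence-free. It is finite-dimensional and $O(4)$-invariant, and its elements descend to $\R^4/\{\pm1\}$. For $H\in\cH$ we have, on each fibre,
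\begin{equation}\label{eq:H}
\Delta_L(\chi H)=O_\infty(r^{-4}),\qquad\cB(\chi H)=O_\infty(r^{-3}).
\end{equation}
The next computation is the one behind the obstruction in~\cite{Biquard}.

\begin{lemma}\label{lem:pairing}
For every $b$ and every nonzero $o\in\cK$ on $P_b$, there is $H\in\cH$ with $\int_{P_b}\langle\Delta_L(\chi H),o\rangle\ne0$.
\end{lemma}

\begin{proof}
Let $\bar o$ be the leading term of $o$, which is homogeneous of degree $-4$. Since $\Delta_Lo=0$, Green's formula gives
\[
\int_{P_b}\langle\Delta_L(\chi H),o\rangle=\lim_{r_1\to\infty}\int_{r=r_1}\big(\langle H,\partial_r\bar o\rangle-\langle\partial_rH,\bar o\rangle\big)=-6\int_{S^3/\{\pm1\}}\langle H,\bar o\rangle .
\]
By Remark~\ref{rem:charts} and the invariance of $\cH$, we may evaluate the right-hand side in the standard chart. For a trace-free symmetric $3\times3$ matrix $S$, put
\[
H_S=\sum_{a,b}S_{ab}\,I_ay\otimes I_by .
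\]
Since $\sum S_{ab}I_aI_b=-\tr S=0$, the trace, divergence and Laplacian of $H_S$ all vanish. So $H_S\in\cH$. The endomorphism $\eta_0$ sends $I_1y,I_2y,I_3y$ to $-y,-I_3y,I_2y$. It follows that
\[
\langle H_S,I_a\eta_0\rangle=\sum_{b,c}S_{bc}\langle I_a\eta_0I_by,I_cy\rangle=-2S_{1a}r^2,\qquad a=1,2,3 .
\]
For $o=\sum c_ao_a$, the integral is thus $12\pi^2\sum c_aS_{1a}$. The first row of $S$ is arbitrary, so this can be made nonzero.
\end{proof}

\begin{prop}\label{prop:solve}
Let $E=O_\infty(r^{-5/2})$ be a section of $S^2W^*$ with $\cB E=0$. Then there is a section $h=O_\infty(r^2)$ with $Lh=-E$.
\end{prop}

\begin{proof}
On each fibre consider
\[
T_b\colon C^{m+2,\alpha}_{-1/2}(S^2W^*)\oplus\cH\to C^{m,\alpha}_{-5/2}(S^2W^*),\qquad T_b(h',H)=\Delta_L(h'+\chi H).
\]
On the horizontal and mixed components, $\Delta_L$ is the rough Laplacian of the fibre, which is an isomorphism. On the vertical component it is the Lichnerowicz Laplacian of the fibre, whose cokernel is $\cK^*$. Lemma~\ref{lem:pairing} says that $\cH$ maps onto this cokernel. Hence $T_b$ is surjective, with finite-dimensional kernel.

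Fix $b_0$. Adjoin to $T_b$ finitely many continuous linear functionals so that, for $m=0$, it becomes an isomorphism at $b_0$. It is then an isomorphism for $b$ in a neighbourhood of $b_0$, and by elliptic regularity the same neighbourhood works for all $m$. Its inverse depends smoothly on $b$. We therefore obtain local solutions of
\[
\Delta_Lh=-2E,\qquad h=h'+\chi H(b),\qquad h'=O_\infty(r^{-1/2}),
\]
with $H(b)$ smooth in $b$. A partition of unity on $B$ combines them into a global solution.

By \eqref{eq:identities}, the rough Laplacian of $\cB h$ on each fibre is $-2\cB E=0$. By \eqref{eq:H}, $\cB h=O(r^{-3/2})$. The maximum principle applied to $|\cB h|^2$ gives $\cB h=0$, and so $Lh=\frac12\Delta_Lh=-E$.
\end{proof}

\subsection{The logarithmic cutoff}

Fix a smooth function $\beta\colon\R\to[0,1]$ which equals $1$ on $(-\infty,\frac14]$ and $0$ on $[\frac12,\infty)$. Put $\beta_t=\beta(\log r/|\log t|)$. This function equals $1$ for $r\le t^{-1/4}$ and is supported in $\{s\le t^{1/2}\}$. For $j\ge1$, its $j$th derivatives in $y$ are $O(r^{-j}/|\log t|)$. With $E$ and $h$ as in Proposition~\ref{prop:solve}, we get $\beta_th=O_\infty(r^2)$ uniformly in $t$, and
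\begin{equation}\label{eq:log}
|E+L(\beta_th)|\le(1-\beta_t)|E|+\big|[L,\beta_t]h\big|\le Ct^{5/8}+\frac{C}{|\log t|}.
\end{equation}

\begin{lemma}\label{lem:corrected}
Fix a balanced connection, let $h$ be given by Proposition~\ref{prop:solve} for $E=E_0$, and put $\hat g_t=G_t+t^2\beta_th$. Then $|\Ric(\hat g_t)|\le C/|\log t|$, and
\begin{equation}\label{eq:close}
|\nabla^j(\hat g_t-G_t)|\le Ct^{1/2}s^{1-j},\qquad j=0,1,2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u=t^2\beta_th$. By \eqref{eq:scale}, $|\nabla^ju|\le Cs^{2-j}$. Since $s\le t^{1/2}$ on the support of $u$, this gives \eqref{eq:close}. It also shows that the quadratic error in \eqref{eq:taylor} is $O(t)$. By Lemma~\ref{lem:expansion}(1),
\[
\nabla^2u=\nabla^{(0)}\nabla^{(0)}(\beta_th)+O(s)
\]
on the support of $u$, so $L_{G_t}u=L(\beta_th)+O(t^{1/2})$. Therefore
\[
\Ric(\hat g_t)=E_0+L(\beta_th)+O(t^{1/2}),
\]
and we conclude by \eqref{eq:log}.
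\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local} for Eguchi-Hanson families]
Take $g^P_t=\hat g_t$, so that (1) holds. On $\{1\le|x|\le3\}$ we have $\hat g_t=G_t$. In the coordinates $(b,x)$, the fibre metric there is $|dx|^2+O(t^4)$ and the connection is $tA(b,x/t)=O(t^{5/2})$, with all derivatives. This gives (2), with the rate used above. Finally, within its fibre any point is at distance at most $1+o(1)$ from $\{|x|\ge1\}$, which gives (3).
\end{proof}

\section{Fibrations with singular fibres}\label{sec:lefschetz}

Let $P_f$ be a Lefschetz family. The zeros of $f$ are treated one at a time, so we describe the construction near one of them. Use $w=f$ as an isometric complex coordinate on a disc $\{|w|<3\varepsilon\}$, with $3\varepsilon\le1$. It does not matter which orientation this induces. Over the disc, $P_f$ is the open subset $\{|q(z)|<3\varepsilon\}$ of $\C^3$, with $w=q(z)$. Let $J$ be its complex structure.

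Put $\ell=t^{4/3}$. Let $\gamma_t$ be $\ell^2$ times the pullback of the metric of Theorem~\ref{thm:Li} under $z\mapsto\ell^{-1/2}z$. It is Ricci-flat, with K\"ahler potential
\begin{equation}\label{eq:potential}
\tfrac12|w|^2+t^2\sqrt{|z|^2+\rho_t}+\phi'_t,
\end{equation}
where
\[
\rho_t=\ell\rho(\ell^{-1/2}z)=\Big(|w|^2+t^2\sqrt{|z|^2+\ell}\Big)^{1/2},\qquad\phi'_t=\ell^2\phi'(\ell^{-1/2}z).
\]
We have $\ell R(\ell^{-1/2}z)=t|z|^{1/2}$ and $\ell^{21/8}=t^{7/2}$. So wherever $\rho_t$ is bounded below by a positive constant, \eqref{eq:Li} with $\delta=-5/8$ gives
\begin{equation}\label{eq:remainder}
|\nabla^j\phi'_t|\le C_jt^{7/2}\big(t|z|^{1/2}\big)^{-j}.
\end{equation}
This is measured with the metric defined by the first two terms of \eqref{eq:potential}.

Over the punctured disc, the form $\vartheta=\ddb\psi$ on the total space is positive on the fibres. The $\vartheta$-orthogonal complement of $V$ is therefore a connection, which we call the \emph{K\"ahler connection}.

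\begin{lemma}\label{lem:match}
The K\"ahler connection is balanced. Let $G_t$ be defined by it. Over any compact subset of the punctured disc, and for $s\le3$,
\begin{equation}\label{eq:match}
|\nabla^j(\gamma_t-G_t)|\le Ct^{1/2}s^{1-j},\qquad j=0,1,2 .
\end{equation}
\end{lemma}

\begin{proof}
The map \eqref{eq:chart} is holomorphic in $w$ for fixed $y$. So in the coordinates $(w,y)$, $J$ is the direct sum of $J_w$ and the complex structure of the disc. By \eqref{eq:psi}, the difference between $\vartheta$ and the Euclidean K\"ahler form in $y$ has vertical, mixed and base components of class $O_\infty(r^{-4})$, $O_\infty(r^{-3})$ and $O_\infty(r^{-2})$ respectively. Hence $A=O_\infty(r^{-3})$, and the connection is decaying. Its horizontal spaces are $J$-invariant, and on them $\vartheta$ is $\mu$ times the area form of $B$, with $\mu=O_\infty(r^{-2})$. The potential $\frac12|w|^2+t^2\psi$ thus defines the metric $G_t+t^2\mu\,g_B$.

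As an endomorphism of $W$, $J$ is independent of $t$ and is $O_\infty(1)$. By \eqref{eq:scale}, $|\nabla^jJ|\le C_js^{-j}$. Consequently, if we add to the potential a function $F$ with $|\nabla^jF|\le C_j\,a\,s^{-j}$ for all $j$, then the metric changes by a tensor whose $j$th derivative is $O(as^{-2-j})$.

We apply this twice. First,
\[
t^2\Big(\sqrt{|z|^2+\rho_t}-\psi\Big)=t^4\,\frac{\sqrt{|z|^2+\ell}}{(\rho_t+|w|)\big(\sqrt{|z|^2+\rho_t}+\psi\big)} .
\]
Here $|w|$ is bounded below and $|z|$ is comparable to $r^2$, so the fraction is $O_\infty(1)$ uniformly on $\{s\le3\}$. By \eqref{eq:scale} we may take $a=t^4$. In particular, the metric of the first two terms of \eqref{eq:potential} differs from $G_t$ by a tensor with $j$th derivative $O(t^2s^{-j})$ for all $j$. So \eqref{eq:remainder} also holds with respect to $G_t$, and for $F=\phi'_t$ we may take $a=t^{7/2}$. Since $s\ge t$, we obtain
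\[
|\nabla^j(\gamma_t-G_t)|\le C\big(t^2+t^4s^{-2}+t^{7/2}s^{-2}\big)s^{-j}\le Ct^{3/2}s^{-j}\le Ct^{1/2}s^{1-j}.
\]

Finally, fix a point of $P_f$ over the punctured disc and let $t\to0$. Since $\Ric(\gamma_t)=0$, \eqref{eq:taylor} and \eqref{eq:match} give $\Ric(G_t)=O(t^{-1/2})$ at that point. So $E_{-1}=0$, and the connection is balanced by Lemma~\ref{lem:expansion}(3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local} for Lefschetz families]
By Lemmas \ref{lem:connection} and~\ref{lem:match}, there is a balanced connection over $B\setminus f^{-1}(0)$ which equals the K\"ahler connection over each set $\{0<|w|\le2\varepsilon\}$. Let $\hat g_t$ be the metric of Lemma~\ref{lem:corrected}, considered over the compact complement of the discs $\{|w|<\varepsilon\}$. Let $\kappa\colon B\to[0,1]$ be smooth, equal to $1$ near the discs $\{|w|\le\varepsilon\}$ and supported in the discs $\{|w|<2\varepsilon\}$. Define
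\[
g_t^P=\kappa\gamma_t+(1-\kappa)\hat g_t .
\]

To prove (1), it suffices to work over an annulus $\{\varepsilon\le|w|\le2\varepsilon\}$. The operator $\nabla^{(0)}$ annihilates $\kappa$ and $d\kappa$, so $|\nabla\kappa|+|\nabla^2\kappa|\le C$. Apply \eqref{eq:taylor} with background $G_t$ to each of $g^P_t$, $\gamma_t$ and $\hat g_t$. By \eqref{eq:close} and \eqref{eq:match}, the quadratic errors are $O(t)$. Hence
\[
\Ric(g^P_t)=\kappa\Ric(\gamma_t)+(1-\kappa)\Ric(\hat g_t)+[L_{G_t},\kappa](\gamma_t-\hat g_t)+O(t).
\]
The commutator is a first order operator with bounded coefficients, so its contribution is $O(t^{1/2})$. This proves (1).

For (2), we need only consider $\gamma_t$ on $\{|w|\le2\varepsilon,\ 1\le|x|\le3\}$. There \eqref{eq:chart} reads
\[
t^2z=z_0(x)+\frac{t^4w}{2|z_0(x)|^2}\,\overline{z_0(x)} .
\]
So in the coordinates $(w,x)$, $J$ differs from the product structure by $O(t^4)$, and the first two terms of \eqref{eq:potential} equal $\frac12|w|^2+\frac12|x|^2+O(t^4)$, with all derivatives. Moreover $\rho_t$ is bounded below, so $\phi'_t=O(t^{7/2})$ with all derivatives by \eqref{eq:remainder}. This proves (2), again with the required rate.

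For (3), let $\Omega$ be the part of $P_f$ over $\{|w|\le\varepsilon\}$ outside $\{|x|>1\}$. On $\Omega$ we have $g^P_t=\gamma_t$ and $\rho_t\le2$. By Theorem~\ref{thm:Li}, $\Omega$ lies in a ball of some absolute radius $C_0$ in the complete noncompact manifold $(\C^3,\gamma_t)$. A ray from any point of $\Omega$ therefore reaches $\partial\Omega$ within length $2C_0$. At that point either $|x|=1$ or $|w|=\varepsilon$. Over the complement of the discs $\{|w|<\varepsilon\}$ we have $g_t^P=(1+o(1))G_t$, and we can move within a fibre as before.
\end{proof}

\section{Examples and applications}\label{sec:examples}

By Theorem~\ref{thm:gluing} and a fixed rescaling, each manifold $M$ of Section~\ref{sec:analysis} is noncollapsed almost Ricci-flat. It remains to choose the families and to rule out Ricci-flat metrics.

We use only the families of Examples \ref{ex:twistor} and~\ref{ex:quadric}. Their fibres are K\"ahler for the standard orientation of $\R^4$, so the matrix $U$ of Remark~\ref{rem:charts} lies in the connected group $SO(4)$. The smooth fibres of $M\to B$ are therefore diffeomorphic to the Kummer K3 surface. Examples \ref{ex:dehn} and~\ref{ex:spin} prove Theorem~\ref{thm:main1}, and Example~\ref{ex:six} proves Theorem~\ref{thm:main2}.

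\begin{ex}\label{ex:dehn}
Let $n\ge5$, and let $B=\R^{n-4}/2\pi\Z^{n-4}$, with first coordinate $\theta$. Take the family $P_f$ with $f=e^{\sqrt{-1}\theta}$ at one singular point of $X_0$, and with $f=1$ at the other fifteen.

\emph{Topology:} $M$ is a K3 bundle over $B$, so $\pi_1(M)=\Z^{n-4}$ and the universal cover is homotopy equivalent to K3. By the Picard-Lefschetz formula, the monodromy around the $\theta$-circle acts on $H^2(\mathrm{K3};\Z)$ as the reflection in the class $\sigma$ of the vanishing sphere. We have $\sigma^2=-2$.

\emph{Obstruction:} Suppose that $M$ has a metric with $\Ric\ge0$. By the Cheeger-Gromoll theorem~\cite{CG}, the universal cover is the product of a Euclidean space and a closed simply connected manifold $N$, and the deck transformations are products of isometries. So $N$ is a $4$-manifold homotopy equivalent to K3, and some isometry of $N$ acts on $H^2$ as the reflection in $\sigma$. As $N$ is spin with $\hat A(N)=2$, the Lichnerowicz formula gives a parallel spinor. Thus $N$ is a hyperk\"ahler K3 surface~\cite{Hitchin}.

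Such a surface has no isometry of this kind; the observation is well known, and appears in~\cite{FL}. Indeed, the isometry preserves the intersection form, hence the orientation, and so it commutes with the Hodge star. Its $(-1)$-eigenspace $\R\sigma$ is then self-dual or anti-self-dual, and $\sigma^2<0$ forces the latter. So $\sigma$ is an integral $(1,1)$-class orthogonal to the K\"ahler class. By Riemann-Roch, $\sigma$ or $-\sigma$ is represented by an effective divisor. This divisor would have zero area, a contradiction.
\end{ex}

\begin{ex}\label{ex:spin}
Let $B$ be a Ricci-flat K3 surface with an elliptic fibration $\zeta\colon B\to S^2$. Take the twistor family $P^\zeta$ at all sixteen points. Then $M$ is the pullback under $\zeta$ of the bundle over $S^2$ whose fibre over $I$ is the Kummer surface of $(\R^4/20\Z^4,I)$. It is a simply connected $8$-manifold.

\emph{Characteristic classes:} The trivial bundle $S^2\times\R^4$, with its tautological complex structure, is the sum of two copies of a line bundle of degree $\pm1$. Let $c\in H^2(B;\Z)$ be the pullback of the Chern class of this line bundle. Up to sign $c$ is the class of an elliptic fibre, so $c\ne0$ and $c^2=0$. The Kummer resolution is crepant, so the vertical tangent bundle $V$ of $M$ has $c_1(V)=2c$. Hence $M$ is spin.

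Fibre integrals of characteristic classes of $V$ are pulled back from $S^2$, so they vanish in degree $4$. A K3 surface has $\hat A=2$ and $p_1=-48$. Writing $p_1=p_1(M)=p_1(B)+p_1(V)$, we find
\[
\hat A(M)=4,\qquad p_1^2=2\cdot48^2 .
\]

Let $\xi\in H^2(M)$ be dual to the exceptional locus over one of the sixteen points. This locus is $B\times\C\mathbb{P}^1$. Its normal bundle has Chern class $2c-2\tau$, where $\tau$ is the positive generator of $H^2(\C\mathbb{P}^1)$. So $\xi$ restricts to $2c-2\tau$ on it, and $p_1$ restricts to $p_1(B)-8c\tau$. For $a\in H^2(B;\R)$, we obtain the intersection numbers
\begin{align*}
\xi^4&=0, & \xi^3a&=-8\,c\cdot a, & \xi^2a^2&=-2\,a\cdot a,\\
p_1\xi^2&=96, & p_1\xi a&=-8\,c\cdot a, & p_1a^2&=-48\,a\cdot a,
\end{align*}
where the dot is the intersection form of $B$. Choose $a$ with $c\cdot a=-3$, and add a real multiple of $c$ to arrange $a\cdot a=3$. Then $u=\xi+a$ satisfies
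\[
u^4=96-36=60,\qquad p_1u^2=96+48-144=0 .
\]

\emph{Obstruction:} For a closed oriented manifold $Y$ and $u\in H^2(Y;\R)$, consider the polynomial
\[
\Pi_{Y,u}(\lambda)=\int_Y\exp\big(u-\lambda p_1(Y)/96\big).
\]
It is multiplicative under products. For a K3 surface it is $(u\cdot u+\lambda)/2$. So for a product of K3 surfaces, with either orientation and any $u$, all its roots are real. For our $M$ and $u$,
\[
\Pi_{M,u}(\lambda)=\frac{u^4}{24}-\frac{\lambda\,p_1u^2}{192}+\frac{\lambda^2p_1^2}{2\cdot96^2}=\frac52+\frac{\lambda^2}4 .
\]
It follows that $Y=M\times(\mathrm{K3})^{m-2}$ is not diffeomorphic to a product of K3 surfaces, for any $m\ge2$.

The manifold $Y$ is simply connected, spin and noncollapsed almost Ricci-flat, and $\hat A(Y)=2^m$. Suppose that it has a metric of nonnegative scalar curvature. By the Lichnerowicz formula there is a parallel spinor. Each de Rham factor of $Y$ is then closed, simply connected and irreducible, with a parallel spinor and nonzero $\hat A$-genus. A factor of dimension $4j$ has holonomy $SU(2j)$, $Sp(j)$ or $\mathrm{Spin}(7)$, and $|\hat A|$ equals $2$, $j+1$ or $1$ respectively \cite{MWang,Joycebook}. These numbers are smaller than $2^j$ when $j\ge2$. As $\hat A(Y)=2^m$, all the factors must be K3 surfaces, a contradiction.
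\end{ex}

\begin{ex}\label{ex:six}
Fix a flat $2$-torus $B$. Choose $2k$ disjoint small closed discs in it, each with a centred, oriented, isometric coordinate $w$. Put $f=w$ on $k$ of them and $f=\bar w$ on the others. The winding numbers on the boundary circles add up to zero, so $f$ extends smoothly to $B$ with no further zeros. Take the Lefschetz family $P_f$ at one singular point of $X_0$, and the family with $f=1$ at the others. Call the resulting manifold $M_k$. The constants $D$ and $v$ of Theorem~\ref{thm:gluing} do not depend on $k$.

\emph{Topology:} A point of $X_1$ defines a section of $M_k\to B$. The complement of the singular fibres is a bundle with simply connected fibre, so the section carries its fundamental group. This group surjects onto $\pi_1(M_k)$, because the singular fibres have codimension two. Hence $\pi_1(M_k)=\Z^2$. Each of the $2k$ singular fibres is a K3 surface with a sphere collapsed to a point, and has Euler characteristic $23$. So the Euler characteristic of $M_k$ is
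\[
24\cdot(-2k)+23\cdot2k=-2k .
\]

\emph{Obstruction:} Every finite cover of $M_k$ has nonzero Euler characteristic, so every $1$-form on it has a zero. In particular, it has no submersion to the circle. It also has $b_1=2$, so by Bochner's theorem a metric with $\Ric\ge0$ would give a nonzero parallel $1$-form. Hence there is no such metric.
\end{ex}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
We work near one singular point, and use the notation of Section~\ref{sec:analysis} with $B$ a point and $P=Z$. In normal coordinates, $g_o=g_e+H_o+O(|x|^4)$, where $H_o$ has homogeneous quadratic coefficients. The Einstein equation at the origin says that $L_{g_e}H_o=\lambda g_e$. So on $Z$ the tensor
\[
E=L(\chi H_o)-\lambda g_Z
\]
is $O_\infty(r^{-4})$, and $\cB E=0$ by \eqref{eq:identities}. Let $h$ be given by Proposition~\ref{prop:solve}. With $x=ty$, put
\[
g_t=G_t+\chi\,(g_o-g_e)+t^2\beta_th .
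\]

On $\{s\le t^{1/2}\}$, the middle term is $t^2\chi H_o+t^4O_\infty(r^4)$ as a tensor on $W$. By \eqref{eq:taylor} and \eqref{eq:log},
\[
\Ric(g_t)-\lambda g_t=E+L(\beta_th)+O(t)=O(1/|\log t|)
\]
there. On $\{s\ge t^{1/2}\}$ we have $g_t-g_o=G_t-g_e$. The $j$th derivatives of this difference are $O(t^4|x|^{-4-j})$, so it is $O(t)$ in $C^2$. We cut it off at a fixed small radius, and obtain $\Ric(g_t)-\lambda g_t=O(t)$ on the rest of $M$. The regions $\{s\le t^{1/2}\}$ have diameter $O(t^{1/2})$, and $|g_t-g_o|=O(t)$ outside them. This gives the Gromov-Hausdorff convergence.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Anderson90} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

\bibitem{Anderson92} M. T. Anderson, \emph{Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. 68 (1992).

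\bibitem{Bartnik} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986).

\bibitem{Besse} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Biquard} O. Biquard, \emph{D\'esingularisation de m\'etriques d'Einstein. I}, Invent. Math. 192 (2013).

\bibitem{BK} S. Brendle and N. Kapouleas, \emph{Gluing Eguchi-Hanson metrics and a question of Page}, Comm. Pure Appl. Math. 70 (2017).

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).

\bibitem{CPS} S.-K. Chiu, D. Platt and C. Spicer, \emph{Nowhere-vanishing harmonic 1-forms on real loci of K3-fibred Calabi-Yau 3-folds}, arXiv:2606.31224.

\bibitem{CR} R. J. Conlon and F. Rochon, \emph{New examples of complete Calabi-Yau metrics on $\C^n$ for $n\ge3$}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

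\bibitem{FL} B. Farb and E. Looijenga, \emph{The Nielsen realization problem for K3 surfaces}, J. Differential Geom. 127 (2024).

\bibitem{Gromov} M. Gromov, \emph{Almost flat manifolds}, J. Differential Geom. 13 (1978).

\bibitem{Hitchin} N. Hitchin, \emph{Compact four-dimensional Einstein manifolds}, J. Differential Geom. 9 (1974).

\bibitem{HHWZ} H. Huang, X.-T. Huang, J. Wang and X. Zhu, \emph{Fibrations, the first Betti number, and almost nonnegative Ricci curvature}, arXiv:2605.24380.

\bibitem{Joycebook} D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem{JK} D. Joyce and S. Karigiannis, \emph{A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi-Hanson spaces}, J. Differential Geom. 117 (2021).

\bibitem{KL} V. Kapovitch and J. Lott, \emph{On noncollapsed almost Ricci-flat 4-manifolds}, Amer. J. Math. 141 (2019); arXiv:1606.09041.

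\bibitem{Li1} Y. Li, \emph{A new complete Calabi-Yau metric on $\C^3$}, Invent. Math. 217 (2019).

\bibitem{Li2} Y. Li, \emph{A gluing construction of collapsing Calabi-Yau metrics on K3 fibred 3-folds}, Geom. Funct. Anal. 29 (2019).

\bibitem{Lott} J. Lott, \emph{The collapsing geometry of almost Ricci-flat 4-manifolds}, Comment. Math. Helv. 95 (2020).

\bibitem{Ozuch} T. Ozuch, \emph{Noncollapsed degeneration of Einstein 4-manifolds, II}, Geom. Topol. 26 (2022); arXiv:1909.12960.

\bibitem{Stenzel} M. B. Stenzel, \emph{Ricci-flat metrics on the complexification of a compact rank one symmetric space}, Manuscripta Math. 80 (1993).

\bibitem{Sung} C. Sung, \emph{Kummer-type constructions of almost Ricci-flat 5-manifolds}, arXiv:2210.16448.

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Degenerations of $\C^n$ and Calabi-Yau metrics}, Duke Math. J. 168 (2019).

\bibitem{JWang} J. Wang, \emph{Fibrations and nilpotent collapsing structure}, arXiv:2611.23726.

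\bibitem{MWang} M. Y. Wang, \emph{Parallel spinors and parallel forms}, Ann. Global Anal. Geom. 7 (1989).

\bibitem{Yamaguchi} T. Yamaguchi, \emph{Manifolds of almost nonnegative Ricci curvature}, J. Differential Geom. 28 (1988).

\end{thebibliography}

\end{document}
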